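\documentclass{article}
\usepackage[a4paper,margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newtheorem{corollary}[proposition]{Corollary}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
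\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}

\title{{\bf Quantization of infinitesimal braidings of the M\"uger center}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove a version of the Drinfeld--Cartier classification for non-symmetric braided tensor categories, in which composition and tensor product may deform along with the constraints. Let $\cC$ be finite over its M\"uger center $\Rep G$, with $G$ reductive. Every first-order deformation of $\cC$ has a symbol, which is an infinitesimal braiding $t$ of the M\"uger center, and the symbol determines the deformation up to $\Ext^3_\cC(I,I)$. A given $t$ occurs if and only if a quadratic expression $t(\mu,\mu)\in\Ext^4_\cC(I,I)$ in a canonical class $\mu$ vanishes. All higher obstructions lie in the quotient of $\Ext^4_\cC(I,I)$ by these expressions. As an application, Drinfeld's uniqueness theorem for quantum groups holds at roots of unity: in every Lie type, and under the usual conditions on the order of the root, varying $q$ gives the universal braided deformation.
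\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this article is the deformation theory of braided tensor categories which are far from symmetric. The model is the symmetric category $\Rep G$ of a reductive group with Lie algebra $\fg$, for which two things are known. First, every infinitesimal braiding $t\in(S^2\fg)^G$ can be quantized with the help of a Drinfeld associator \cite{DrGal,Car}. Second, these quantizations exhaust the braided deformations \cite{DrQH,DrGal}. For simple $\fg$ this characterizes the Drinfeld--Jimbo quantum group near $q=1$.

\vspace{0.3cm}
\noindent
Infinitesimal braidings of non-symmetric categories were introduced in \cite{ABSW} and studied cohomologically in \cite{FGS}. Esposito, Rivezzi, Schnitzer and Weber \cite{ERSW} quantize them when they commute with the braiding, or when $[t^{12},t^{23}]=0$. In these works, as in Yetter's theory \cite{Yet}, the composition and the tensor product of morphisms stay fixed. The basic non-symmetric example lies outside this framework. Indeed, the category $\Rep G_\zeta$ of Lusztig's quantum group at a root of unity $\zeta$ is deformed by setting $q=\zeta e^\hbar$, and this changes the composition, since the category becomes generically semisimple.

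\vspace{0.3cm}
\noindent
One is led to ask which infinitesimal datum is quantized here, and whether such data account for all deformations, as they do in the symmetric case. Our answer is that the datum is an infinitesimal braiding of the \emph{M\"uger center}. It need not extend to the ambient category. Let $\cC$ be finite over its M\"uger center $\Rep G$, in the sense of Definition \ref{def:finite}, and write $H^n(\cC)=\Ext^n_\cC(I,I)$. We construct a class $\mu\in\Ext^2_\cC(I,\fg^*)$ and an exact sequence
\begin{equation}\label{eq:main}
0\longrightarrow H^3(\cC)\longrightarrow T^1(\cC)\xrightarrow{\ s\ }(S^2\fg)^G\xrightarrow{\ t\,\mapsto\, t(\mu,\mu)\ }H^4(\cC)\longrightarrow T^2(\cC)\longrightarrow 0 .
\end{equation}
Here $T^1(\cC)$ is the space of all first-order braided deformations, and $T^2(\cC)$ contains the obstructions of all orders (Theorem \ref{thm:main}). If $H^2(\cC)$, $H^3(\cC)$ and $H^4(\cC)$ vanish, then $\cC$ has a universal deformation with the same base as that of its M\"uger center. This applies to $\Rep G_\zeta$ and shows that Lusztig's family is universal (Theorem \ref{thm:lusztig}). It follows that every formal deformation of $\Rep G_\zeta$ with fixed composition is equivalent to the trivial one, so the wider notion of deformation cannot be avoided. The obstruction $t(\mu,\mu)$ has no counterpart for $\Rep G$. For graded modules over a small quantum group it rules out every $t\neq0$ (Proposition \ref{prop:graded}).

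\vspace{0.3cm}
\noindent
The proof builds on earlier ideas. That $E_n$-algebras are deformed through their higher centers is due to Lurie \cite{HA} and Francis \cite{Fra}. For monoidal $\infty$-categories this was developed by To\"en \cite{Toen} and Chen \cite{Chen}, who also treat $\Rep G$, and Proposition \ref{prop:tangent} is the form of their result that we need. For trivial $G$, the sequence \eqref{eq:main} is a braided relative of Taillefer's description of bialgebra cohomology by Ext groups \cite{Tai}. Our main step is the computation of the derived M\"uger center of a non-symmetric category (Theorem \ref{thm:center}). It starts from the invertibility theorem of Brochier, Jordan, Safronov and Snyder \cite{BJSS}, a relative version of which was proved at the abelian level by Kinnear \cite{Kin}. The equation $t(\mu,\mu)=0$ has the form of the identity which Gaiotto and Witten impose on a moment map in order to gauge it with a Chern--Simons term \cite{GW}; this analogy is not used in the proofs. The closest result on roots of unity known to us is that of Snyder and Spencer \cite{SS}, who determine by skein theory the infinitesimal pivotal deformations of the tilting category of quantum $G_2$.

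\vspace{0.3cm}
\noindent
\emph{Limitations and further research.} The sequence \eqref{eq:main} settles the first-order problem, and it settles the formal problem when $T^2(\cC)=0$. We expect that $t(\mu,\mu)=0$ is always sufficient for a quantization to all orders, but we do not prove this. We also do not treat M\"uger centers which are not Tannakian.

\vspace{0.3cm}
\noindent
\emph{Structure of the paper.} Sections \ref{sec:2.1} and \ref{sec:2.2} introduce the categories and the deformations under consideration, and Section \ref{sec:2.3} collects the results we quote from higher algebra. The derived M\"uger center is computed in Section \ref{sec:3}, first in the non-degenerate case and then by descent. In Section \ref{sec:4.1} we relate it to deformations, and in Section \ref{sec:4.2} we prove the main theorem. Quantum groups are discussed in Sections \ref{sec:4.3} and \ref{sec:4.4}.

\subsubsection*{Conventions and notations}

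The field $\Bbbk$ is algebraically closed of characteristic zero. Tensor categories are understood as in \cite{EGNO}, with unit $I$ and braiding $\sigma$. Reductive groups need not be connected. Complexes are graded cohomologically, and \emph{connective} means concentrated in degrees $\leq0$. Artin algebras are commutative and local with residue field $\Bbbk$, and a bar denotes reduction to $\Bbbk$.

\section{Preliminaries}

\subsection{Categories finite over their M\"uger center}\label{sec:2.1}

The M\"uger center of a braided tensor category $\cC$ consists of the objects $X$ with $\sigma_{Y,X}\circ\sigma_{X,Y}=\id$ for all $Y$. It is closed under subquotients. If it consists of sums of copies of $I$, then $\cC$ is called non-degenerate. If it is $\Rep G$, the regular representation $O=\mathcal O(G)$ is a commutative algebra in $\Ind\cC$.

\begin{definition}\label{def:finite}
Let $\cC$ be a braided tensor category with enough projectives, whose M\"uger center is $\Rep G$ for a reductive group $G$. We say that $\cC$ is \textbf{finite over its M\"uger center} if the category of $O$-modules in $\Ind\cC$ is $\Ind\cC_0$ for a non-degenerate finite braided tensor category $\cC_0$.
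\end{definition}

\noindent
In this case $H^*(\cC_0)=\Ext^*_\cC(I,O)$, so that $H^*(\cC)=H^*(\cC_0)^G$. In particular $H^1(\cC)=0$ by \cite[Theorem 4.4.1]{EGNO}. The infinitesimal braidings of $\Rep G$ which commute with the symmetry are given by the invariant symmetric tensors $t\in(S^2\fg)^G$, and we use the two terms interchangeably.

\begin{example}\label{ex:list}
The following categories are finite over their M\"uger center.
\begin{enumerate}
\item[i.)] The category $\Rep G$, and every non-degenerate finite braided tensor category.
\item[ii.)] Let $G$ be simple and simply connected. Let $\zeta$ be a root of unity of odd order $\ell$, where $\ell$ exceeds the Coxeter number, is prime to the determinant $d$ of the Cartan matrix, and is prime to $3$ in type $G_2$. Choose $\zeta^{1/d}$ of order $\ell$. The category $\Rep G_\zeta$ of finite-dimensional type $1$ modules over Lusztig's quantum group is braided \cite{Lus} and has enough projectives \cite{APW}. Its M\"uger center is $\Rep G$, embedded by the quantum Frobenius, and $\cC_0=\Rep u_\zeta(\fg)$ is the category of the small quantum group \cite{AG,DEN}.
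\item[iii.)] In the situation of ii.), let $T\subset G$ be a maximal torus. The category $\Rep u_\zeta T$ of $u_\zeta(\fg)$-modules with a compatible grading by the weight lattice has M\"uger center $\Rep T$, formed by the weights divisible by $\ell$. Again $\cC_0=\Rep u_\zeta(\fg)$.
\end{enumerate}
\end{example}

\noindent
For ii.) and iii.) we shall use the theorem of Ginzburg and Kumar \cite{GK}. Let $\mathsf N\subset\fg$ be the nilpotent cone. Then there is a $G$-equivariant isomorphism of graded algebras
\begin{equation}\label{eq:GK}
H^*(\Rep u_\zeta(\fg))\cong\mathcal O(\mathsf N),\qquad\text{with linear functions in degree }2.
\end{equation}

\subsection{Deformations}\label{sec:2.2}

From now on $\cC$ is finite over its M\"uger center $\Rep G$. Simple objects need not survive a deformation of the composition, so we deform the projective ones. Let $\cP^\circ\subset\cC$ be the full subcategory of projective objects, and let $\cP$ consist of their direct sums with copies of $I$. Then $\cP$ is a rigid braided category, $\cP^\circ$ is a tensor ideal, and projective objects are injective \cite[Propositions 4.2.12 and 6.1.3]{EGNO}. Since $H^1(\cC)=0$, we obtain
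\begin{equation}\label{eq:ext1}
\Ext^1_\cC(X,Y)=0\qquad\text{for all }X,Y\text{ in }\cP.
\end{equation}
The category $\Ind\cC$ is recovered as the category of linear presheaves on $\cP^\circ$.

\begin{definition}\label{def:def}
A \textbf{deformation} of $\cC$ over an Artin algebra $\Lambda$ is a $\Lambda$-linear braided monoidal category $\cP_\Lambda$ with free morphism modules, together with a braided equivalence $\cP_\Lambda\otimes_\Lambda\Bbbk\simeq\cP$. Two deformations are \textbf{equivalent} if there is a $\Lambda$-linear braided equivalence between them whose reduction is monoidally isomorphic to the identity. A \textbf{formal deformation} is a compatible system of deformations over the algebras $\Bbbk[\hbar]/(\hbar^n)$.
\end{definition}

\noindent
A deformation in the sense of \cite[Section 4]{ERSW} restricts to a formal deformation in this sense. To construct others we use the following standard lemma.

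\begin{lemma}\label{lem:flat}
Let $X,Y$ be modules over a $\Lambda$-algebra or a $\Lambda$-linear category which are free over $\Lambda$. If $\Ext^1(\bar X,\bar Y)=0$, then $\Hom(X,Y)$ is free over $\Lambda$ and reduces to $\Hom(\bar X,\bar Y)$.
\end{lemma}
\begin{proof}
An extension of $X$ by $\bar Y$ splits over $\Lambda$. It is therefore pulled back from its reduction, and so it splits. By induction on the length, $\Ext^1(X,Y\otimes_\Lambda N)=0$ for all finite $\Lambda$-modules $N$. Hence $N\mapsto\Hom(X,Y\otimes_\Lambda N)$ is exact. It follows that this functor is $\Hom(X,Y)\otimes_\Lambda-$, and that $\Hom(X,Y)$ is flat, thus free.
\end{proof}

\begin{example}\label{ex:lusztig}
Let $\cC=\Rep G_\zeta$ and $\Lambda=\Bbbk[\hbar]/(\hbar^n)$. Specialize Lusztig's integral form at $q^{1/d}=\zeta^{1/d}e^{\hbar/d}$. Consider the integrable type $1$ modules which are free of finite rank over $\Lambda$ and have projective reduction. Let $\cP_\Lambda$ consist of their sums with copies of the trivial module. The proof of Lemma \ref{lem:flat} applies to integrable modules, so by \eqref{eq:ext1} the morphism modules of $\cP_\Lambda$ are free and have the right reduction.

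\noindent
The Steinberg module $\mathrm{St}$ is projective \cite{APW}. Hence every indecomposable projective is a summand of $\mathrm{St}\otimes\mathrm{St}^*\otimes W$ for a Weyl module $W$. These tensor products lift to $\Lambda$, and so do their idempotents. We obtain a formal deformation of $\Rep G_\zeta$, which we call \textbf{Lusztig's family}.
\end{example}

\subsection{Derived categories and centers}\label{sec:2.3}

Let $\mathrm{Pr}$ be the symmetric monoidal $\infty$-category of presentable stable $\Bbbk$-linear categories and colimit-preserving functors \cite{HA}. Its unit is the derived category $\cV$ of vector spaces. Functor categories and tensor products of categories are formed in $\mathrm{Pr}$, and generation is meant under colimits and shifts. For a small linear category $\cQ$, we write $\Mod(\cQ)$ for the derived category of linear presheaves on $\cQ$.

\begin{lemma}\label{lem:loc}
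Let $\cT$ be a rigid braided $\Lambda$-linear category with flat morphism modules, and let $\cT^\circ$ be a tensor ideal. Then $\Mod(\cT^\circ)$ is an $E_2$-monoidal localization of $\Mod(\cT)$, with its Day convolution.
\end{lemma}
\begin{proof}
Restriction to $\cT^\circ$ is a localization. For a presheaf $F$ and objects $X,Q$ of $\cT$ we have $(F\otimes X)(Q)\simeq F(Q\otimes X^*)$. So the kernel of restriction is a tensor ideal, and \cite[Proposition 2.2.1.9]{HA} applies.
\end{proof}

\noindent
Taking $\cT=\cC$ or $\cT=\cP$ makes $\cD=\Mod(\cP^\circ)$ an $E_2$-algebra in $\mathrm{Pr}$. It is the derived category of $\Ind\cC$, and its tensor product extends the one of $\cC$. Put $\cE=\Mod(\Rep G)$, the derived category of $G$-modules. The tensor product $\Rep G\times\cC\to\cC$ is a braided functor, so $\cD$ is a module over the commutative algebra $\cE$ in the $\infty$-category of $E_2$-algebras. We shall use the following facts.

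\begin{enumerate}
\item[(F1)] Let $\cB$ be a monoidal category generated by dualizable objects. If the right adjoint of a $\cB$-linear functor preserves colimits, then it is $\cB$-linear. Indeed, its lax linear structure is invertible on dualizable objects.

\item[(F2)] For an algebra $R$ in $\cB$ and a right $\cB$-module $\cN$, one has $\cN\otimes_\cB\Mod_R(\cB)\simeq\Mod_R(\cN)$ \cite[Theorem 4.8.4.6]{HA}.

\item[(F3)] The $E_2$-modules over $\cD$ are the left modules over the monoidal category $U(\cD)=\int_{S^1\times\mathbb R}\cD$ \cite[Section 3]{Fra}. In particular, $U(\cD)$ acts on $\cD$. The functor $U$ is symmetric monoidal, preserves geometric realizations, and commutes with symmetric monoidal colimit-preserving changes of the ambient category. By excision, $U(\cD)\simeq\cD\otimes_\cB\cD$, where $\cB=\cD\otimes\cD^{\mathrm{mop}}$ acts by tensoring on both sides and $\cD^{\mathrm{mop}}$ has the opposite tensor product. The inclusion of a disc gives a functor $\iota\colon\cD\to U(\cD)$ with generating image, and $\iota(X)$ acts on $\cD$ as $X\otimes-$.

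\item[(F4)] For a morphism $f\colon\cD\to\cD'$ of $E_2$-algebras, the centralizer of $f$ is $Z(f)=\Fun_{U(\cD)}(\cD,\cD')$. There is a natural fiber sequence of spaces
\[
\Omega^2_f\Map_{E_2}(\cD,\cD')\longrightarrow Z(f)^\times\longrightarrow(\cD')^\times .
\]
Here $(-)^\times$ is the space of invertible objects, and the second map is evaluation at $I$ \cite[Theorems 5.3.1.30 and 5.3.2.5]{HA}.\footnote{These results assume a presentable ambient category. We apply them to $\kappa$-compactly generated categories and functors preserving $\kappa$-compact objects, for a large regular cardinal $\kappa$. The inclusion into $\mathrm{Pr}$ preserves colimits and tensor products, and it is an inclusion of connected components on mapping spaces. So it does not affect the loop spaces which we use.}

\item[(F5)] Let $\cC_0$ be a non-degenerate finite braided tensor category. Form $U(\Ind\cC_0)$ among ordinary presentable linear categories. Then its action on $\Ind\cC_0$ gives an equivalence with the category of colimit-preserving endofunctors of $\Ind\cC_0$. This is the cofactorizability theorem of \cite{BJSS}.
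\end{enumerate}

\section{The derived M\"uger center}\label{sec:3}

Let $\fZ$ be the complex of endomorphisms of the identity functor in $\Fun_{U(\cD)}(\cD,\cD)$. Evaluation at the unit is a morphism
\[
\mathrm{ev}\colon\fZ\longrightarrow A:=\RHom_\cD(I,I),\qquad H^n(A)=H^n(\cC).
\]
In this section we compute $\fZ$ and $\mathrm{ev}$.

\subsection{The non-degenerate case}

We have $\cV\simeq\Mod_O(\cE)$, and by (F2) the base change $\cD_0=\cD\otimes_\cE\cV$ is $\Mod_O(\cD)$. It is generated by the compact objects $O\otimes P$ with $P$ in $\cP^\circ$. The morphism complexes $\RHom_\cD(P,O\otimes Q)$ between them are concentrated in degree $0$. Hence $\cD_0$ is the derived category of $\Ind\cC_0$, and its tensor product is derived from the exact tensor product of $\cC_0$. We first prove a derived version of (F5).

\begin{proposition}\label{prop:nondeg}
The action $a_0\colon U(\cD_0)\to\Fun(\cD_0,\cD_0)$ is an equivalence.
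\end{proposition}
\begin{proof}
In this proof $P,Q$ denote projective objects of $\cC_0$. Put $\cB=\cD_0\otimes\cD_0^{\mathrm{mop}}$, and let $M\colon\cB\to\cD_0$ be the action on the unit. It sends the dualizable generators $P\boxtimes Q$ to the projective objects $P\otimes Q$, and every projective object is a summand of one of these. So the right adjoint $M^R$ is t-exact, conservative and colimit-preserving. It is $\cB$-linear by (F1). By the Barr--Beck--Lurie theorem, $\cD_0\simeq\Mod_R(\cB)$ for the algebra $R=M^R(I)$, which lies in the heart. Now (F2) and (F3) give
\[
U(\cD_0)\simeq\Mod_R(\cD_0),\qquad\RHom(\iota P,\iota Q)\simeq\RHom_{\cD_0}(P,Q\cdot R).
\]
The object $Q\cdot R$ lies in the heart, because the tensor product of $\cC_0$ is exact. Thus the objects $\iota P$ are compact generators whose morphism complexes are concentrated in degree $0$.

The same argument applies to the connective parts. Passing from a connective part to its heart is tensoring with the category of sets, which commutes with $U$. Hence the heart of $U(\cD_0)$ is $U(\Ind\cC_0)$, and the functor which $a_0$ induces on hearts is the equivalence of (F5).

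Write $\cC_0$ as the category of modules over a finite-dimensional algebra $B$. Then $\Fun(\cD_0,\cD_0)$ is the derived category of $B$-bimodules. The exact functor $a_0(\iota P)=P\otimes-$ corresponds to a finite-dimensional bimodule $K_P$. For simple modules $S,S'$, the complex
\[
\RHom_{B\otimes B^\op}\big(K_P,\Hom_\Bbbk(S,S')\big)\simeq\RHom_B(P\otimes S,S')
\]
is concentrated in degree $0$, since $P\otimes S$ is projective. Every simple bimodule has the form $\Hom_\Bbbk(S,S')$, so $K_P$ is projective. Therefore the morphism complexes between the $K_P$ are concentrated in degree $0$ as well. By (F5), the functor $a_0$ is bijective on morphisms between the $\iota P$, and the $K_P$ generate. So $a_0$ is fully faithful on a set of compact generators and maps it to a set of compact generators.
\end{proof}

\subsection{Descent along the M\"uger center}

By (F3), the pair $(U(\cD),\cD)$ of an algebra and a module is itself a module over $(U(\cE),\cE)$. Base change along $U(\cE)\to\cE$ yields an $\cE$-linear monoidal functor
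\[
a\colon\ \cH:=U(\cD)\otimes_{U(\cE)}\cE\longrightarrow\Fun_\cE(\cD,\cD),
\]
through which the action of $U(\cD)$ factors.

\begin{proposition}\label{prop:rel}
The functor $a$ is an equivalence, and $\cH$ is generated by dualizable objects.
\end{proposition}
\begin{proof}
We apply $-\otimes_\cE\cV=\Mod_O(-)$. By (F3), the source becomes $U(\cD)\otimes_{U(\cE)}U(\cV)\simeq U(\cD_0)$. The target becomes $\Fun_\cE(\cD,\Mod_O(\cD))\simeq\Fun(\cD_0,\cD_0)$. The functor $a$ becomes $a_0$, which is an equivalence.

Since $G$ is reductive, the trivial module is a direct summand of $O$. So $\RHom(X,Y)$ is a natural retract of $\RHom(X,O\otimes Y)=\RHom_O(O\otimes X,O\otimes Y)$, and $a$ is fully faithful. Moreover, every object $Y$ of the target is a retract of $O\otimes Y$, which underlies an $O$-module and thus lies in the image of $a$. Hence $a$ is an equivalence.

Finally, $\cH$ is generated by the images of the objects $\iota P$ with $P$ in $\cP^\circ$. These correspond to the functors $P\otimes-$, which have adjoints on both sides in $\Fun_\cE(\cD,\cD)$.
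\end{proof}

\begin{lemma}\label{lem:double}
The monoidal functor $\cE\to\Fun_\cH(\cD,\cD)$, $W\mapsto W\otimes-$, is an equivalence.
\end{lemma}
\begin{proof}
Let $P$ be the projective cover of $I$ in $\cC$, and let $r\colon\cD\to\cE$ be right adjoint to $W\mapsto W\otimes P$. It preserves colimits, and it is $\cE$-linear by (F1). An irreducible $G$-module $W$ is simple in $\cC$. So $\RHom_\cE(W,r(I))=\Hom_\cC(P,W^*)$ is $\Bbbk$ if $W$ is trivial and $0$ otherwise. Thus $r(I)=\Bbbk$, which shows that $\cE$ is a retract of $\cD$ as an $\cE$-module.

For every $\cE$-module $\cN$ there is a natural functor $\cN\to\Fun_\cH(\Fun_\cE(\cN,\cD),\cD)$. By Proposition \ref{prop:rel} it is an equivalence for $\cN=\cD$. Hence it is an equivalence for the retract $\cN=\cE$.
\end{proof}

\subsection{The center and the moment class}

For $\mu\in\Ext^2_\cC(I,\fg^*)$ and $t\in(S^2\fg)^G$, we write $t(\mu,\mu)\in H^4(\cC)$ for the composition
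\[
I\xrightarrow{\ \mu\ }\fg^*[2]\xrightarrow{\ \id\otimes\mu\ }\fg^*\otimes\fg^*[4]\xrightarrow{\ t\ }I[4].
\]

\begin{theorem}\label{thm:center}
We have $H^{2j}(\fZ)\cong(S^j\fg)^G$ for all $j\geq0$, and the remaining cohomology of $\fZ$ vanishes. There is a canonical class $\mu\in\Ext^2_\cC(I,\fg^*)$, the \textbf{moment class}, such that
\[
\mathrm{ev}(\xi)=\xi\circ\mu\quad\text{for }\xi\in\fg^G,\qquad\qquad\mathrm{ev}(t)=t(\mu,\mu)\quad\text{for }t\in(S^2\fg)^G.
\]
\end{theorem}
\begin{proof}
Put $\cM=\cH\otimes_{U(\cD)}\cD$. Extension of scalars gives
\[
\Fun_{U(\cD)}(\cD,\cD)\simeq\Fun_\cH(\cM,\cD),
\]
and the identity functor corresponds to the action $m\colon\cM\to\cD$. So $\fZ$ is the endomorphism complex of $m$.

We first describe $m$ as an $\cE$-linear functor, where $\cE$ acts on all categories through $\iota\colon\cE\to U(\cE)$. The category $U(\cE)=\cE\otimes_{\cE\otimes\cE}\cE$ consists of the quasi-coherent complexes on the adjoint quotient $G/G$ \cite{BFN}. In other words, it is the category of modules in $\cE$ over $\mathcal O(G)$ with the conjugation action. The functor $U(\cE)\to\cE$ takes the derived fiber at $1\in G$. Therefore
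\[
\cE\otimes_{U(\cE)}\cE\simeq\Mod_L(\cE),\qquad L=\Bbbk\otimes^{\mathbf L}_{\mathcal O(G)}\Bbbk\simeq S(\fg^*[1]).
\]
Since $U(\cE)$ acts on $\cD$ through $\cE$, it follows that
\[
\cM\simeq\cE\otimes_{U(\cE)}\cD\simeq\Mod_L(\cD),\qquad m\simeq\Bbbk\otimes_L-.
\]
The right adjoint $m^R$ is restriction of scalars along $L\to\Bbbk$, so it preserves colimits. As an $\cE$-linear comonad, $mm^R$ is tensoring with the coalgebra $\Bbbk\otimes_L\Bbbk\simeq S(\fg^*[2])$.

Next we take the action of $\cH$ into account. By (F1) and Proposition \ref{prop:rel}, the functor $m^R$ is $\cH$-linear. By Lemma \ref{lem:double}, the $\cH$-linear comonad $mm^R$ is therefore $V\otimes-$ for a coalgebra $V$ in $\cE$. The functor $\cE\to\cD$ is t-exact, and it is fully faithful on hearts. Evaluating the two descriptions of $mm^R$ at $I$, we see that $H^*(V)$ and $S(\fg^*[2])$ are isomorphic graded coalgebras in $\Rep G$. As $\Rep G$ is semisimple, morphisms in $\cE$ are determined up to homotopy by their effect on cohomology. We conclude that
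\[
V\simeq\bigoplus\nolimits_{j\geq0}(S^j\fg)^*[2j],
\]
with the coproduct dual to the product of $S\fg$. Now adjunction and Lemma \ref{lem:double} give
\[
\fZ=\RHom(m,m)\simeq\RHom(mm^R,\id_\cD)\simeq\RHom_\cE(V,\Bbbk),
\]
where the first two complexes are formed in categories of $\cH$-linear functors. This proves the first claim.

Let $\tilde I$ be the image of $I$ in $\cM$, so that $m(\tilde I)=I$. The unit of the adjunction gives a coaction
\[
\eta\colon I=m(\tilde I)\longrightarrow mm^Rm(\tilde I)=V\otimes I
\]
in $\cD$. By construction, $\mathrm{ev}$ sends $\phi\colon V\to\Bbbk[n]$ to $\phi\circ\eta$. Let $\mu_j\in\Ext^{2j}_\cC(I,(S^j\fg)^*)$ be the components of $\eta$, and put $\mu=\mu_1$. This gives the formula for $\mathrm{ev}(\xi)$. Let $\Delta\colon(S^2\fg)^*\to\fg^*\otimes\fg^*$ be dual to the product. Coassociativity of $\eta$ gives $\Delta\circ\mu_2=(\id\otimes\mu)\circ\mu$. An invariant symmetric tensor $t$ corresponds to $\phi=t\circ\Delta$, and so $\mathrm{ev}(t)=t\circ\Delta\circ\mu_2=t(\mu,\mu)$.
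\end{proof}

\section{Deforming braided tensor categories}\label{sec:4}

\subsection{The moduli problem}\label{sec:4.1}

To obtain an obstruction theory, we extend Definition \ref{def:def} to connective Artin dg algebras $\Lambda$. Let $\mathsf M_\Lambda$ be the following symmetric monoidal $\infty$-category. Its objects are the categories $\Mod(\cQ)$, together with their connective parts, where $\cQ$ is a small dg category over $\Lambda$ with connective morphism complexes. Its morphisms are the $\Lambda$-linear functors which preserve colimits and connective objects. Let $\Def(\Lambda)$ be the space of $E_2$-algebras $\cD_\Lambda$ in $\mathsf M_\Lambda$ equipped with an equivalence $\cD_\Lambda\otimes_\Lambda\Bbbk\simeq\cD$.

We use two forms of Nakayama's lemma. Reduction is conservative on connective objects, and compact projective objects lift, uniquely up to isomorphism, along surjections of Artin algebras. In particular, a connective object with compact projective reduction is compact projective.

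\begin{lemma}\label{lem:compare}
For an ordinary Artin algebra $\Lambda$, the set $\pi_0\Def(\Lambda)$ is naturally the set of equivalence classes of deformations of $\cC$ over $\Lambda$.
\end{lemma}
\begin{proof}
Let $\cD_\Lambda$ be given. Call a connective object flat if its reduction lies in the heart. Flat objects are $\Lambda$-free presheaves on the category of compact projectives, so they form an ordinary category. The unit and the compact projectives are flat. Their finite sums form a full subcategory $\cP_\Lambda$, which is closed under tensor products by Nakayama's lemma. It is a deformation by \eqref{eq:ext1} and Lemma \ref{lem:flat}.

Conversely, let $\cP_\Lambda$ be a deformation. It is rigid: lifts of an evaluation and a coevaluation satisfy the zigzag identities up to automorphisms, which can be absorbed. The lifts of projective objects form a tensor ideal $\cP_\Lambda^\circ$. By Lemma \ref{lem:loc}, we get a point $\cD_\Lambda=\Mod(\cP^\circ_\Lambda)$ of $\Def(\Lambda)$ and a braided functor $\cP_\Lambda\to\cD_\Lambda$. This functor takes flat values and is fully faithful after reduction. So it is fully faithful by Lemma \ref{lem:flat}, and the first construction recovers $\cP_\Lambda$.

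If we start from $\cD_\Lambda$ instead, the inclusion of $\cP_\Lambda$ extends to an $E_2$-monoidal functor $\Mod(\cP_\Lambda)\to\cD_\Lambda$. It agrees with restriction to $\cP_\Lambda^\circ$ on representable presheaves, so it is the localization of Lemma \ref{lem:loc}. Thus the second construction recovers $\cD_\Lambda$.
\end{proof}

\begin{lemma}\label{lem:patch}
Let $\Lambda=\Lambda_0\times_{\Lambda_{01}}\Lambda_1$, where both maps are surjective on $H^0$. Then
\[
\Def(\Lambda)\simeq\Def(\Lambda_0)\times_{\Def(\Lambda_{01})}\Def(\Lambda_1).
\]
\end{lemma}
\begin{proof}
By \cite[Theorem 16.2.0.2]{SAG}, a connective $\Lambda$-module is the same as a compatible pair of connective modules over $\Lambda_0$ and $\Lambda_1$. A morphism $\Mod(\cQ)\to\Mod(\cQ')$ in $\mathsf M_\Lambda$ is a $\Lambda$-linear functor from $\cQ\otimes_\Lambda\cQ'^{\op}$ to connective $\Lambda$-modules. Hence the symmetric monoidal functor
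\[
\mathsf M_\Lambda\longrightarrow\mathsf M_{\Lambda_0}\times_{\mathsf M_{\Lambda_{01}}}\mathsf M_{\Lambda_1}
\]
is fully faithful. Given an object of the target, present its three components by their categories of compact projectives. By Nakayama's lemma we may use the same set of objects for all three. The fiber product $\cQ$ of these dg categories has connective morphism complexes, and by the same theorem $\Mod(\cQ)$ is a preimage. So the functor is an equivalence, and it remains to pass to $E_2$-algebras.
\end{proof}

\noindent
Thus $\Def$ is a formal moduli problem in the sense of \cite{SAG}. We obtain vector spaces
\[
T^0(\cC)=\pi_1\Def(\Bbbk[\epsilon]),\qquad T^1(\cC)=\pi_0\Def(\Bbbk[\epsilon]),\qquad T^2(\cC)=\pi_0\Def(\Bbbk\oplus\Bbbk[1]),
\]
where $\epsilon^2=0$. The first consists of the infinitesimal braided autoequivalences of $\cC$, and the second of its first-order deformations.

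\begin{proposition}\label{prop:tangent}
Let $F$ be the homotopy fiber of $\mathrm{ev}\colon\fZ\to A$. Then $T^j(\cC)\cong H^{j+3}(F)$ for $j=0,1,2$.
\end{proposition}
\begin{proof}
Let $N$ be a finite-dimensional connective complex, and let $\Lambda=\Bbbk\oplus N$ be the trivial square-zero extension. Let $f\colon\cD\to\cD'=\Mod_\Lambda(\cD)$ be the base change. A $\Lambda$-linear endofunctor of $\cD'$ which reduces to the identity is an equivalence in $\mathsf M_\Lambda$. So $\Omega\Def(\Lambda)$ is the fiber over $\id$ of
\[
\Map_{E_2}(\cD,\cD')\longrightarrow\Map_{E_2}(\cD,\cD).
\]
Looping (F4) once identifies $\Omega^3_f\Map_{E_2}(\cD,\cD')$ with the fiber of $\Aut_{Z(f)}(f)\to\Aut_{\cD'}(I)$, and likewise for $\id$ in place of $f$.

We have $Z(f)=\Mod_\Lambda(Z(\id))$. Since $N$ is finite-dimensional, the endomorphism complex of $f$ is $\fZ\oplus(\fZ\otimes N)$. In the same way, the endomorphism complex of $I$ in $\cD'$ is $A\oplus(A\otimes N)$. The automorphisms which reduce to the identity therefore form the spaces $\Omega^\infty(\fZ\otimes N)$ and $\Omega^\infty(A\otimes N)$. Taking fibers, we obtain an equivalence
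\[
\Omega^4\Def(\Bbbk\oplus N)\simeq\Omega^\infty(F\otimes N),
\]
which is natural in $N$. By Lemma \ref{lem:patch}, $\Def(\Bbbk\oplus N)\simeq\Omega\Def(\Bbbk\oplus N[1])$. Hence
\[
\pi_i\Def(\Bbbk\oplus\Bbbk[n])\cong\pi_{i+5}\Def(\Bbbk\oplus\Bbbk[n+5])\cong H^{n+4-i}(F).
\]
These isomorphisms are additive, and they are $\Bbbk$-linear by naturality.
\end{proof}

\subsection{The quantization theorem}\label{sec:4.2}

\begin{definition}
The \textbf{symbol} of a first-order deformation is its image under
\[
s\colon T^1(\cC)\cong H^4(F)\longrightarrow H^4(\fZ)\cong(S^2\fg)^G.
\]
A \textbf{quantization} of $t\in(S^2\fg)^G$ is a formal deformation of $\cC$ whose first-order part has symbol $t$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\cC$ be finite over its M\"uger center $\Rep G$, and let $\mu$ be its moment class.
\begin{enumerate}
\item[i.)] The sequence \eqref{eq:main} is exact. Thus an infinitesimal braiding $t$ of the M\"uger center is the symbol of a first-order deformation of $\cC$ if and only if $t(\mu,\mu)=0$. In this case the first-order deformations with symbol $t$ form a torsor over $H^3(\cC)$. Moreover, $T^0(\cC)\cong H^2(\cC)/\{\xi\circ\mu:\xi\in\fg^G\}$.
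\item[ii.)] The category $\cC$ has a versal deformation with base $\Bbbk[[x_1,\dots,x_n]]/(f_1,\dots,f_r)$, where $n=\dim T^1(\cC)$ and $r\leq\dim T^2(\cC)$. It is universal if $T^0(\cC)=0$.
\item[iii.)] Suppose that $H^4(\cC)$ is spanned by the classes $t(\mu,\mu)$. Then every first-order deformation extends to a formal one. In particular, $t$ admits a quantization if and only if $t(\mu,\mu)=0$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Theorem \ref{thm:center}, we have $H^3(\fZ)=H^5(\fZ)=0$. So the long exact sequence of $F\to\fZ\to A$ breaks into
\begin{gather*}
H^2(\fZ)\to H^2(\cC)\to H^3(F)\to0,\\
0\to H^3(\cC)\to H^4(F)\to H^4(\fZ)\to H^4(\cC)\to H^5(F)\to0.
\end{gather*}
Now i.) follows from Proposition \ref{prop:tangent} and the formulas for $\mathrm{ev}$. The spaces $H^n(\cC)$ are finite-dimensional, since $\cC$ has enough projectives. Hence so are the $T^j(\cC)$.

Let $\Lambda'\to\Lambda$ be a surjection of ordinary Artin algebras whose kernel $J$ is killed by the maximal ideal. Then $\Lambda'\simeq\Lambda\times_{\Bbbk\oplus J[1]}\Bbbk$, and Lemma \ref{lem:patch} gives a natural fiber sequence
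\begin{equation}\label{eq:obs}
\Def(\Lambda')\longrightarrow\Def(\Lambda)\longrightarrow\Def(\Bbbk\oplus J[1]).
\end{equation}
So a deformation over $\Lambda$ has a natural obstruction class in $T^2(\cC)\otimes J$, which vanishes if and only if it lifts to $\Lambda'$. By Lemmas \ref{lem:compare} and \ref{lem:patch}, the functor of equivalence classes of deformations satisfies the conditions (H1)--(H3) of Schlessinger \cite{Sch}. It thus has a hull, and the number of relations of a hull is bounded by the dimension of an obstruction space.

If $T^0(\cC)=0$, then \eqref{eq:obs} shows that $\pi_1\Def(\Lambda')\to\pi_1\Def(\Lambda)$ is injective at every base point. By induction, all these groups are trivial. Then $\pi_0\Def$ preserves the fiber products of Lemma \ref{lem:patch} among ordinary Artin algebras, and the hull is universal. This proves ii.).

The hypothesis of iii.) says that $T^2(\cC)=0$, so no obstruction arises at any order.
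\end{proof}

\begin{corollary}\label{cor:same}
If $H^n(\cC)=0$ for $n=2,3,4$, then every infinitesimal braiding of the M\"uger center admits a quantization. Moreover, $\cC$ has a universal deformation with smooth base, and the symbol identifies the tangent space of this base with $(S^2\fg)^G$.
\end{corollary}

\begin{corollary}\label{cor:nondeg}
If $\cC$ is finite and non-degenerate, then $T^j(\cC)\cong H^{j+2}(\cC)$ for $j=0,1,2$. In particular, by \eqref{eq:GK}, every deformation of $\Rep u_\zeta(\fg)$ is trivial.
\end{corollary}

\begin{remark}
For $\cC=\Rep G$, Corollary \ref{cor:same} gives the base of Drinfeld's classification. Replacing $\sigma$ by $\sigma\circ(\id+\frac\epsilon2t)$ defines a linear map $(S^2\fg)^G\to T^1(\Rep G)$. It is injective, because the square of the new braiding is $\id+\epsilon t$. So its composition with $s$ is an automorphism of $(S^2\fg)^G$, which for simple $\fg$ is a non-zero scalar. We have not computed this normalization, and none of our statements depends on it.
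\end{remark}

\subsection{Quantum groups at roots of unity}\label{sec:4.3}

Let $G$ and $\zeta$ be as in Example \ref{ex:list} ii.). We can now extend Drinfeld's uniqueness theorem from $q=1$ to $q=\zeta$.

\begin{theorem}\label{thm:lusztig}
Lusztig's family is the universal deformation of $\Rep G_\zeta$. That is, every deformation over an Artin algebra $\Lambda$ is equivalent to the one with parameter $q=\zeta e^{x}$, for a unique $x$ in the maximal ideal of $\Lambda$. The symbol of Lusztig's family is a non-zero multiple of the Casimir tensor of the M\"uger center.
\end{theorem}
\begin{proof}
By \eqref{eq:GK}, we have $H^*(\Rep G_\zeta)=\mathcal O(\mathsf N)^G=\Bbbk$. The space $(S^2\fg)^G$ is spanned by the Casimir tensor. So Corollary \ref{cor:same} provides a universal deformation over a power series ring in one variable, and $s$ is bijective. It remains to show that Lusztig's family is non-trivial modulo $\hbar^2$, for then its classifying map is an isomorphism.

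Let $\lambda=(\ell-1)\rho$ be the highest weight of $\mathrm{St}$. Let $Q$ be the projective cover of the simple module of highest weight $2\lambda$. This simple module occurs exactly once in $\mathrm{St}\otimes\mathrm{St}$. In any deformation, $Q$ and $\mathrm{St}$ have lifts which are unique up to isomorphism, and $\Hom(Q,\mathrm{St}\otimes\mathrm{St})$ is free of rank one. The square of the braiding acts on it by a scalar $c$, which depends only on the equivalence class of the deformation. For the trivial deformation, $c$ lies in $\Bbbk$.

In Lusztig's family, a generator of this module maps onto the weight space of weight $2\lambda$, because its reduction does. On this weight space the square of the braiding is $q^{\pm2(\lambda,\lambda)}$, where the sign depends only on conventions. Hence
\[
c\equiv\zeta^{\pm2(\lambda,\lambda)}\big(1\pm2(\lambda,\lambda)\hbar\big)\pmod{\hbar^2},
\]
which does not lie in $\Bbbk$.
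\end{proof}

\begin{corollary}
Let $\hat\cC$ be a formal deformation of $\Rep G_\zeta$ with undeformed composition, for instance one of the quantizations constructed in \cite{ERSW}. Then $\hat\cC$ is equivalent to the trivial deformation, in the sense of Definition \ref{def:def}, modulo every power of $\hbar$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:lusztig}, the deformation $\hat\cC$ is given by $q=\zeta e^{x}$ for some $x\in\hbar\Bbbk[[\hbar]]$. Since $\Rep G_\zeta$ is not semisimple, there is a projective object $P$ such that $\End(P)$ is not semisimple. Consider the discriminant of the trace form of this algebra. It vanishes in $\hat\cC$. In Lusztig's family it is a non-zero power series $\delta(\hbar)$, because finite-dimensional modules are semisimple when $q$ is not a root of unity. So $\delta(x)=0$, which forces $x=0$.
\end{proof}

\subsection{An obstructed example}\label{sec:4.4}

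We finish by showing that the obstruction $t(\mu,\mu)$ does occur. Let $\cC=\Rep u_\zeta T$ be the category of Example \ref{ex:list} iii.), and let $\ft$ be the Lie algebra of $T$. Every $t\in S^2\ft$ is an infinitesimal braiding of its M\"uger center $\Rep T$, and each of them can be quantized on $\Rep T$.

\begin{proposition}\label{prop:graded}
For $\cC=\Rep u_\zeta T$ we have $t(\mu,\mu)\neq0$ whenever $t\neq0$, and every deformation of $\cC$ is trivial.
\end{proposition}
\begin{proof}
By \eqref{eq:GK}, we have $H^*(\cC)=\mathcal O(\mathsf N)^T$. So $H^2(\cC)=\ft^*$ and $H^3(\cC)=0$.

We first show that $T^0(\cC)=0$. The action of $T$ on $\cC_0$ has a derivative $\alpha\colon\ft\to T^0(\cC_0)^T$. It is injective, because $\ft$ acts faithfully on $H^2(\cC_0)=\fg^*$. By Corollary \ref{cor:nondeg}, its target is $H^2(\cC_0)^T=\ft^*$, so $\alpha$ is bijective.

Let $\Phi$ be a braided autoequivalence over $\Bbbk[\epsilon]$ which lifts the identity of $\cC$. As $H^1(\cC)=0$, it fixes the characters $\Bbbk_\chi$ of $T$ up to isomorphism. Its monoidal structure on them is a symmetric $2$-cocycle on a lattice, and hence a coboundary. Choose a trivialization of $\Phi$ on $\Rep T$. Then $\Phi$ fixes the algebra $O$ and induces an element $\Phi_0$ of $T^0(\cC_0)^T$. Multiplying the trivialization by $\chi\mapsto1+\epsilon\chi(\xi)$ changes $\Phi_0$ by $\pm\alpha(\xi)$. So we may assume that $\Phi_0$ is monoidally isomorphic to the identity. On a free module $O\otimes X$, such an isomorphism is an element of $\bigoplus_\chi\Hom(X,\Bbbk_\chi\otimes\Phi X)$, whose components with $\chi\neq0$ are divisible by $\epsilon$. The components with $\chi=0$ therefore form a monoidal isomorphism $\id\to\Phi$. This proves that $T^0(\cC)=0$.

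By Theorem \ref{thm:main} i.), the map $\xi\mapsto\xi\circ\mu$ is then an isomorphism $\ft\to\ft^*$. It identifies $t\mapsto t(\mu,\mu)$ with the map $S^2\ft^*\to\mathcal O(\mathsf N)$ obtained by projecting $\fg$ to $\ft$ along the root spaces. The only quadrics vanishing on $\mathsf N$ are the multiples of the Killing form \cite{Kos}, which does not factor through this projection. So the map is injective, and \eqref{eq:main} gives $T^1(\cC)=0$. The last claim follows from Theorem \ref{thm:main} ii.).
\end{proof}

\end{document}
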